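\documentclass[11pt]{amsart}

\usepackage{amsmath,amsfonts,amssymb,amsthm,enumerate}
\usepackage{hyperref}

\def\Z{\mathbb Z}
\def\R{\mathbb R}
\def\Q{\mathbb Q}
\def\C{\mathbb C}
\def\F{\mathbb F}
\newcommand{\cO}{\mathcal O}
\newcommand{\Nm}{\mathrm N}
\newcommand{\fp}{\mathfrak p}
\newcommand{\fq}{\mathfrak q}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fl}{\mathfrak l}
\newcommand{\fg}{\mathfrak g}
\newcommand{\bt}{\mathbf t}
\newcommand{\bx}{\mathbf x}
\newcommand{\ba}{\mathbf a}
\newcommand{\be}{\mathbf e}
\newcommand{\bh}{\mathbf h}
\newcommand{\one}{\mathbf 1}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}

\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newtheorem{remark}{Remark}

\begin{document}
\title[Nonabelian $2$-descent in pencils]{Nonabelian $2$-descent and rational points in pencils of hyperelliptic curves}
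\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $f$ be a separable polynomial of degree at least four and $K$ any number field containing its roots. We prove that $100\%$ of the curves $y^2=(ax+b)f(x)$ have no $K$-points besides their Weierstrass points. The same holds, over every sufficiently large number field, in any pencil of hyperelliptic curves with rational branch points and an odd number of singular members, each arising from a simple collision of two branch points. No assumption is made on Mordell--Weil ranks. The proof combines the nonabelian $(x-T)$ map with a sieve for Selmer sets ramified at the values of arbitrarily many binary linear forms.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

In a family of curves of genus $g\geq 2$, one expects almost every member to have only the rational points that the family forces on it (see for instance \cite{stoll} and \cite{PS14}). For hyperelliptic curves the main evidence comes from $2$-descent. Bhargava \cite{bhargava} and Poonen and Stoll \cite{PS14} confirm the expectation for a proportion of curves which tends to $1$ with $g$. In a fixed genus their arguments stop short of density one. In \cite{PS14}, for example, Chabauty's method is needed to separate the known point from hypothetical points near it, and a Selmer element in the wrong position defeats it. Density one is known in families with enough local obstructions \cite{LS16}. For the quadratic twists of a fixed hyperelliptic curve it was proved recently by Barcau and \c{T}urca\c{s} \cite{BT26}. There, the points that descent cannot distinguish from a Weierstrass point lift to finitely many fixed curves, so that Faltings' theorem applies.

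The simplest families with varying moduli are obtained by moving a single branch point:
\[
y^2=(ax+b)f(x).
\]
Two new difficulties appear. The $2$-coverings now vary in moduli, so Faltings' theorem says nothing about them collectively. Also, the bad primes divide at least five linear forms in only two variables, so they cannot be varied independently as they can in a family of twists. This paper overcomes both.

\begin{theorem}\label{thm:one}
Let $K$ be a number field, and let $f\in K[x]$ be separable of degree at least $4$, with all its roots in $K$. For a set of pairs $(a,b)\in\cO_K^2$ of density one, every $K$-point of the smooth projective curve $y^2=(ax+b)f(x)$ is a Weierstrass point.
\end{theorem}

\subsection{$2$-descent in a pencil}
Write $\langle\bx,\ba\rangle=x_1a_2-x_2a_1$. Let $g\geq2$ and let $V$ be a set with $2g+2$ elements. For $j\in V$ let $\ba_j(\bt)$ be a pair of forms over $K$ of degree $\delta_j\geq0$ in $\bt=(t_1,t_2)$. We consider the hyperelliptic curves
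\[
X_\bt:\quad y^2=F(\bx,\bt):=\prod_{j\in V}\langle\bx,\ba_j(\bt)\rangle .
\]
Put $\Delta_{jk}=\langle\ba_j,\ba_k\rangle$ and $\Delta=\prod_{j<k}\Delta_{jk}$. The singular members are given by the zeros of $\Delta$, a binary form of degree $n=(2g+1)\sum\delta_j$.

\begin{theorem}\label{thm:main}
Suppose that $\Delta$ is a product of an odd number of pairwise non-proportional linear forms over $K$. Suppose also that $\sqrt{-1}\in K$, or that at least five of the $\delta_j$ are zero. Then for a set of $\bt\in\cO_K^2$ of density one, $X_\bt(K)$ consists of the $2g+2$ Weierstrass points.
\end{theorem}

Thus, given any such family over $\overline\Q$ with $\Delta$ squarefree of odd degree, the conclusion holds over every number field containing a fixed one.

The proof has three steps. First, the $(x-T)$ map of Cassels and Schaefer \cite{schaefer}, used on the curve as in \cite{BS09}, shows that for most $\bt$ every point has the same class as a Weierstrass point. If that Weierstrass point is put at infinity, the numbers $x-\alpha$, for $\alpha$ a finite branch point, are then squares $u_\alpha^2$ up to a common factor.

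Second, we descend again with the elements $u_\alpha+u_\beta$. They form the analogue, for a Weierstrass base point, of Dogra's nonabelian $(x-T)$ map \cite{dogra}, and they define a class in
\[
H^1(K,\wedge^2J[2])\oplus H^1(K,J[2]),
\]
where $J$ is the Jacobian. In \cite{dogra} this map serves to bound a Bloch--Kato Selmer group. Here we apply it directly to rational points, and show that for most $\bt$ the class is unramified outside a fixed set of primes.

Third, we deduce that the point gives rise to a point on one of finitely many twisted Fermat quartics. Behind this step is the discovery of Bogomolov and Tschinkel \cite{BT02} that every hyperelliptic curve has an \'etale cover dominating a fixed curve of genus at least two.

All three steps use one analytic statement, Theorem \ref{thm:sieve}. It says that when a descent problem imposes more local conditions than it offers choices of ramification, for most $\bt$ its solutions are monomials in the linear factors of $\Delta$. Counting by labelled prime factors goes back to Heath-Brown \cite{HB93}, and a numerical criterion similar to ours is used for twists in \cite{BT26}. In a pencil one must in addition control residue symbols of the large prime factors of many linear forms at once. The Green--Tao--Ziegler theorem has been used to do this on sparse sets of parameters where the forms are essentially prime (see \cite{HSW}, \cite{KP}). To treat almost all parameters we use an elementary argument instead, which moves a factor from one divisor of a linear form to another (Proposition \ref{prop:switch}).

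\subsection{Notation}
Let $\nu=[K:\Q]$, $\cO=\cO_K$ and $K_\R=K\otimes\R$. We write $\Nm$ for the absolute norm, and $\|\cdot\|$ for the largest archimedean absolute value of an element or of the entries of a vector. Densities in $\cO^2$ are taken over the boxes $\|\bt\|\leq T$ as $T\to\infty$. We use two standard counts without comment. A fractional ideal $\mathfrak a$ has $O(X^\nu/\Nm\mathfrak a)$ nonzero elements of size at most $X$. A convex subset $B$ of a cube of side $X$ in $\R^k$ contains $\mathrm{vol}(B)q^{-k}+O((1+X/q)^{k-1})$ points from each class of $\Z^k$ modulo $q$. Standard basis vectors are written $\be_i$, and their sum is $\one$.

\section{Overdetermined local conditions}\label{sec:conditions}

Let $L_e$, for $e\in E$, be $n\geq2$ pairwise non-proportional binary linear forms over $\cO$, and put $A_e=L_e(\bt)$. Let $\ell\geq2$ be an integer with $\mu_\ell\subset K$, and identify $\mu_\ell$ with $\Z/\ell$. Choose a positive integer $\Pi$ divisible by $\ell\cdot(2n)!$, by the resultant of any two of the $L_e$, and by an integral ideal from each ideal class. Let $S$ be the set of primes of $K$ dividing $\Pi$. To \emph{enlarge} $S$ is to replace $\Pi$ by a multiple.

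The ring $\cO_S$ is a principal ideal domain. For each prime $\fp\notin S$ choose $\pi_\fp\in\cO$ with $\pi_\fp\cO=\fp\mathfrak c$ for some $\mathfrak c\mid\Pi$, and with all archimedean absolute values $\asymp\Nm\fp^{1/\nu}$. For $\alpha\in K^\times$ let $[\alpha,\fp]\in\Z/\ell$ be the $\ell$th power residue symbol of $\alpha\pi_\fp^{-v_\fp(\alpha)}$. For a finite $\Z/\ell$-module $M$, both $v_\fp$ and $[\cdot,\fp]$ extend to homomorphisms $K^\times\otimes M\to M$.

Call $\bt\in\cO^2$ \emph{regular} if $\prod A_e$ is nonzero and squarefree in $\cO_S$. The other $\bt$ have upper density $O(\sum_{\fp\notin S}\Nm\fp^{-2})$, which tends to zero as $S$ grows. Let $P_e$ be the set of primes outside $S$ dividing $A_e$.

\begin{definition}
A \emph{system of local conditions} consists of a finite $\Z/\ell$-module $M$, nonempty sets $C_e\subset M$ of \emph{labels}, subgroups $G_{e,c}\subset M$ for $c\in C_e$, and elements $\beta(\fp,e,c,\bt)\in M$ which depend on $\bt$ only modulo $\fp^2$. A \emph{solution} at a regular $\bt$ is an element $\xi\in K^\times\otimes M$ such that $v_\fp(\xi)=0$ for $\fp$ outside $S\cup\bigcup P_e$, and such that for $\fp\in P_e$
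\[
c:=v_\fp(\xi)\in C_e\qquad\text{and}\qquad[\xi,\fp]\in\beta(\fp,e,c,\bt)+G_{e,c}.
\]
\end{definition}

\begin{definition}
A subgroup $U\subset M$ is \emph{relevant} if it is nonzero and is generated by elements of $\bigcup_e(C_e-C_e)$. Put
\[
\sigma_e(U)=\max_{b\in M}\sum_{c\in C_e\cap(b+U)}\frac1{[U+G_{e,c}:G_{e,c}]},\qquad\sigma(U)=\sum_{e\in E}\sigma_e(U).
\]
The system is \emph{overdetermined} if $\sigma(U)<n$ for every relevant $U$.
\end{definition}

\begin{theorem}\label{thm:sieve}
Given an overdetermined system and $\epsilon>0$, there is an enlargement $S'$ of $S$ with the following property. For all regular $\bt$ outside a set of upper density at most $\epsilon$, every solution has the form
\[
\xi=\kappa+\sum_{e\in E}A_e\otimes c_e,\qquad\kappa\in\cO_{S'}^\times\otimes M,\quad c_e\in C_e.
\]
\end{theorem}

This is proved in sections \ref{sec:small} and \ref{sec:large}. Solutions of the displayed form are easy to analyse by means of the next lemma.

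\begin{lemma}\label{lem:degree}
For all $\bt$ outside a set of density zero, the following holds for every $e\in E$, every $\kappa\in\cO_S^\times$ and all integers $n_{e'}$. If $\kappa\prod_{e'}A_{e'}^{n_{e'}}$ is an $\ell$th power in $K_\fp$ for every $\fp\in P_e$, then its degree $\sum n_{e'}$ is divisible by $\ell$. If moreover all $n_{e'}$ are zero, then $\kappa$ is an $\ell$th power in $K$.
\end{lemma}
\begin{proof}
Modulo $\ell$th powers there are finitely many monomials, so fix one which violates the conclusion. Call $\fp\notin S$ a witness if $v_\fp(A_e)=1$, the other $A_{e'}$ are units at $\fp$, and the monomial is not an $\ell$th power in $K_\fp$. This is a condition on $\bt$ modulo $\fp^2$. If the degree is not divisible by $\ell$, scaling $\bt$ by units shows that the condition has density $\gg1/\Nm\fp$ for every $\fp$. In the remaining case the same is true for a set of $\fp$ of positive density, by Chebotarev's theorem. By the Chinese remainder theorem, almost every $\bt$ has a witness.
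\end{proof}

We say that a statement holds \emph{for most $\bt$} if, for every $\epsilon>0$, it holds after enlarging $S$ and discarding a set of $\bt$ of upper density at most $\epsilon$. The irregular $\bt$ are always discarded. The statements to which we apply this phrase remain true when $S$ is enlarged further, so we may combine finitely many of them.

\section{The $(x-T)$ map}

In this section and the next we work under the hypotheses of Theorem \ref{thm:main}. In particular $\sum\delta_j$ is odd. We take the $L_e$ to be the linear factors of $\Delta$, and $\ell=2$ until stated otherwise. Say that $e$ has \emph{type} $\{i,j\}$ if $L_e$ divides $\Delta_{ij}$. There are $\delta_i+\delta_j$ indices of this type. Enlarge $S$ so that the $\ba_j$ have coefficients in $\cO_S$ and each $\Delta_{ij}$ is an $S$-unit times a product of the $L_e$.

In our first two systems, $C_e$ and $G_{e,c}$ are given by a recipe which depends only on the type and makes sense for every pair $\{i,j\}$. Writing $\sigma_{ij}$ for the resulting value of $\sigma_e(U)$, we have
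\begin{equation}\label{eq:vertex}
\sigma(U)-n=\sum_{i\in V}\delta_i\Sigma_i,\qquad\Sigma_i:=\sum_{j\neq i}(\sigma_{ij}-1).
\end{equation}

A non-Weierstrass point of $X_\bt(K)$ gives a pair $\bx$ of coprime elements of $\cO_S$ such that the numbers $B_j=\langle\bx,\ba_j(\bt)\rangle$ have a nonzero square as their product. They satisfy the Pl\"ucker relations
\begin{equation}\label{eq:plucker}
B_j\Delta_{ik}-B_k\Delta_{ij}=B_i\Delta_{jk}.
\end{equation}

\begin{proposition}\label{prop:first}
For most $\bt$, every non-Weierstrass point of $X_\bt(K)$ has the following property. There are $o\in V$, $\kappa\in\cO_S^\times$, and nonzero elements $w$ and $u_j$ of $\cO_S$, for $j\in V':=V-\{o\}$, such that the $u_j$ are pairwise coprime, $B_j=\kappa\Delta_{oj}u_j^2$, and
\begin{equation}\label{eq:cover}
u_j^2-u_k^2=D_{jk}w^2,\qquad D_{jk}:=\Delta_{jk}\prod_{i\in V'-\{j,k\}}\Delta_{oi}.
\end{equation}
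\end{proposition}
\begin{proof}
Take $M=\F_2^V$ and $\xi=(B_j)_j$.

\emph{Local conditions.} A prime outside $S$ which divides $B_j$ and $B_k$ divides $\Delta_{jk}$. Hence $v_\fp(\xi)=0$ for $\fp\notin S\cup\bigcup P_e$. Let $\fp\in P_e$, with $e$ of type $\{i,j\}$. For $k\neq i,j$ we have $B_i\Delta_{kj}-B_j\Delta_{ki}=B_k\Delta_{ij}$, so there are two cases.
\begin{enumerate}[(a)]
\item $B_i$ and $B_j$ are units at $\fp$. Then $v_\fp(\xi)=0$, and $B_iB_j\Delta_{ki}\Delta_{kj}\in K_\fp^{\times2}$ for $k\neq i,j$.
\item Both are divisible by $\fp$. Then the other $B_k$ are units, and the smaller of $v_\fp(B_i)$ and $v_\fp(B_j)$ is $1$. Thus $v_\fp(\xi)=\be_i+\be_j$. By \eqref{eq:plucker}, $B_kB_l\Delta_{ik}\Delta_{il}\in K_\fp^{\times2}$ for $k,l\neq i,j$.
\end{enumerate}
So $\xi$ solves a system with $C_e=\{0,\be_i+\be_j\}$, in which the two subgroups are $\{m:m_i=m_j\}$ and $\langle\be_i,\be_j,\one\rangle$ respectively.

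\emph{The system is overdetermined.} A relevant $U$ is spanned by the vectors $\be_i+\be_j$ attached to the edges of a graph on $V$. It consists of the vectors with sum zero on each connected component. Some component with more than one vertex contains a vertex with $\delta_i>0$. For $k\neq i,j$, the vector $\be_i+\be_k$ lies in neither subgroup attached to $\{i,j\}$. This gives the following bounds.
\begin{itemize}
\item If $i$ and $j$ lie in different components, then $\sigma_{ij}\leq1$, and $\sigma_{ij}\leq1/2$ unless both are isolated.
\item If $\{i,j\}$ is a component, then $\sigma_{ij}\leq2$.
\item If $i$ and $j$ lie in a larger component, then $\sigma_{ij}\leq1$. If that component is $V$, then $\sigma_{ij}=1/2+2^{1-2g}<1$.
\end{itemize}
Hence $\Sigma_i\leq0$ if $i$ is isolated, $\Sigma_i\leq1-g<0$ if its component has two vertices, and $\Sigma_i<0$ if it has more. By \eqref{eq:vertex}, $\sigma(U)<n$.

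\emph{Monomial solutions.} By Theorem \ref{thm:sieve}, for most $\bt$ there are $\eta_e\in\{0,1\}$ such that all primes of $P_e$ are in case (a) if $\eta_e=0$ and in case (b) if $\eta_e=1$. Up to $S$-units and squares, $B_j$ is the product of the $A_e^{\eta_e}$ over the $e$ whose type contains $j$. Let $h_j\in\F_2$ be the degree of this product plus $\delta_j$. For $e$ of type $\{i,j\}$, Lemma \ref{lem:degree} shows that $h_i=h_j$ if $\eta_e=0$, and that $h$ is constant on $V-\{i,j\}$ if $\eta_e=1$.

Since $\sum h_j=\sum\delta_j=1$ and $\#V$ is even, $h$ is not constant. A vertex with $\delta_i>0$ shares a type with every other vertex, so there is an $e$ of some type $\{i,j\}$ with $h_i\neq h_j$. Then $\eta_e=1$, and so $h$ is constant away from a single vertex $o$, where it takes the other value. It follows that $\eta_e=1$ exactly when the type of $e$ contains $o$. Thus $B_j\in\kappa_j\Delta_{oj}K^{\times2}$ for $j\in V'$, with $\kappa_j\in\cO_S^\times$.

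The $\kappa_j$ agree modulo squares, by the last assertion of Lemma \ref{lem:degree}. Indeed, if $\delta_o>0$ we apply it to (b) for all types $\{o,i\}$. Otherwise some $i\in V'$ has $\delta_i>0$, and we apply it to (a), with $k=o$, for all types $\{i,j\}\subset V'$.

We may therefore write $B_j=\kappa\Delta_{oj}u_j^2$ and $B_o=\kappa w^2\prod_{j}\Delta_{oj}$. The $u_j$ and $w$ lie in $\cO_S$ because $\bt$ is regular. The $u_j$ are pairwise coprime because case (b) does not occur for types contained in $V'$. Finally \eqref{eq:cover} is \eqref{eq:plucker} with $i=o$.
\end{proof}

\section{The nonabelian $(x-T)$ map}

Each $u_j$ in Proposition \ref{prop:first} is determined only up to sign, and $u_j\equiv\pm u_k$ modulo each prime dividing $D_{jk}$. We now show that all these local signs come from one global choice. Note that every $D_{jk}$ has degree $\sum\delta_i+(2g-2)\delta_o$, which is odd.

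\begin{proposition}\label{prop:second}
For most $\bt$, the signs of the $u_j$ can be chosen so that $u_j+u_k$ is coprime to $D_{jk}$ in $\cO_S$ for all $j\neq k$ in $V'$.
\end{proposition}
\begin{proof}
Fix $o$. Let $M$ be the $\F_2$-vector space with basis $\be_{jk}$ indexed by the unordered pairs in $V'$, and let $\xi=(u_j+u_k)_{jk}$. We view elements of $M$ as graphs on $V'$. A \emph{cut} of a subset $I\subset V'$ is the graph of all pairs in $I$ with $s_j\neq s_k$, for some function $s:I\to\{\pm1\}$. The cuts of $I$ form a subspace, consisting of the graphs on $I$ with an even number of edges in each triangle. A nonzero cut of $I$ is bipartite and has no isolated vertex in $I$.

\emph{Local conditions.} Since $u_j+u_k$ and $u_j-u_k$ are coprime, \eqref{eq:cover} shows that $v_\fp(u_j+u_k)$ is odd exactly when $\fp\mid D_{jk}$ and $u_j\equiv-u_k$ modulo $\fp$.

Let $\fp\in P_e$ with $e$ of type $\{o,i\}$. Then $\fp$ divides $D_{jk}$ exactly when $j,k\neq i$. So there are a unit $u$ at $\fp$ and signs $s_j$ with $u_j\equiv s_ju$ for $j\neq i$. The label $c=v_\fp(\xi)$ is the corresponding cut of $V'-\{i\}$. Changing the sign of $u$ if necessary, we may take $s$ to be determined by $c$. If $c_{jk}=0$ then $u_j+u_k\equiv2s_ju$, and if $c_{jk}=1$ then $u_j-u_k\equiv2s_ju$. In both cases
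\begin{equation}\label{eq:typeI}
s_j(u_j+u_k)D_{jk}^{c_{jk}}\in2uK_\fp^{\times2}\qquad(j,k\neq i).
\end{equation}
We let $C_e$ be the space of cuts of $V'-\{i\}$, and $G_{e,c}$ the span of $\one$ and the $\be_{ik}$.

Now let $e$ have type $\{i,j\}\subset V'$. Then $u_j\equiv su_i$ for a sign $s$. The label $c$ is $0$ if $s=1$ and $\be_{ij}$ if $s=-1$. For $k\in V'-\{i,j\}$ we have
\[
v_\fp(u_j-su_i)=2v_\fp(w)+1>v_\fp(u_k+su_i),
\]
so $(u_k+u_j)/(u_k+su_i)\equiv1$ modulo $\fp$. Hence
\begin{equation}\label{eq:typeII}
(u_i+u_k)(u_j+u_k)D_{ki}^{c_{ij}}\in K_\fp^{\times2}.
\end{equation}
We let $C_e=\{0,\be_{ij}\}$, and $G_{e,c}$ the kernel of $\phi_{ij}:m\mapsto(m_{ik}+m_{jk})_{k\neq i,j}$. With these choices $\xi$ solves a system of local conditions.

\emph{The system is overdetermined.} Let $U$ be relevant. For the type $\{o,i\}$, the space of labels injects into the quotient of $M$ by the attached subgroup, because the complete graph on $V'-\{i\}$ is not a cut. So $\sigma_{oi}\leq1$. The inequality is strict if $U$ contains a graph whose restriction to $V'-\{i\}$ is neither a cut nor the complement of a cut.

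For $l\in V'$, let $r$ be the number of $k$ with $\be_{lk}\in U$. The vectors $\phi_{lk}(\be_{lk'})$, for $k'\neq k,l$, are linearly independent. So $\sigma_{lk}\leq2^{2-r}$ for $r$ values of $k\in V'$, and $\sigma_{lk}\leq2^{-r}$ for the other $2g-r$ values. It follows that $\Sigma_l\leq0$, with strict inequality if $r>0$. (For $r=1$ the bound is $1-(2g-1)/2$.) The inequality is also strict if $U$ contains a nonzero cut of $V'-\{l\}$, since no $\phi_{lk}$ kills such a cut. Thus no term of \eqref{eq:vertex} is positive, and we must find a negative one.

The group $U$ contains a nonzero label $c\in C_e$ for some $e$. If $\delta_o=0$, the type of $e$ contains some $l\in V'$ with $\delta_l>0$, and we have just seen that $\Sigma_l<0$. Suppose $\delta_o>0$. The graph $c$ is bipartite, with an edge $jk$ and an isolated vertex $l$. Choose $i\in V'-\{j,k,l\}$. The restriction of $c$ to $V'-\{i\}$ is not a cut, as it is nonzero and $l$ is isolated. If its complement were a cut, it would be the star at $l$, and $c$ would contain a complete graph on $2g-1\geq3$ vertices. This is impossible, so $\sigma_{oi}<1$ and $\Sigma_o<0$.

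\emph{Monomial solutions.} By Theorem \ref{thm:sieve}, for most $\bt$ we have $\xi=\kappa'+\sum A_e\otimes c_e$ with $\kappa'\in\cO_S^\times\otimes M$. Put $\gamma=\sum c_e$. We apply Lemma \ref{lem:degree} to \eqref{eq:typeI} and \eqref{eq:typeII}, using that $\deg D_{jk}$ is odd. This gives:
\begin{enumerate}[(a)]
\item if $e$ has type $\{o,i\}$, then $\gamma_{jk}+(c_e)_{jk}$ is the same for all pairs in $V'-\{i\}$;
\item if $e$ has type $\{i,j\}\subset V'$, then $\gamma_{ik}+\gamma_{jk}=(c_e)_{ij}$ for all $k\in V'-\{i,j\}$.
\end{enumerate}
Let $\tau$ assign to each triangle in $V'$ the sum of $\gamma$ over its edges. In case (a), $\tau$ is constant on the triangles avoiding $i$. In case (b), it is constant on the triangles containing $i$ and $j$.

We claim that $\tau$ is constant. If $\delta_o>0$, this follows from (a), as two triangles with a common edge avoid a common vertex. If $\delta_l>0$ for some $l\in V'$, then $\tau$ is constant on the triangles avoiding $l$, and also on those containing $l$. The two constants agree because $\tau$ sums to zero over the faces of a tetrahedron.

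So $\gamma+\tau\one$ is a cut of $V'$. It agrees with $c_e$ on $V'-\{i\}$ in case (a), and on the pair $ij$ in case (b). Change the signs of the $u_j$ on one side of this cut. Then $u_j\equiv u_k$ modulo every prime outside $S$ dividing $D_{jk}$, as required.
\end{proof}

\subsection{Descent to Fermat quartics}
For each $o$ we choose four elements of $V'$ and call them $1,2,3,4$. If at least five of the $\delta_j$ vanish, we arrange that $\delta_1=\dots=\delta_4=0$. Otherwise we arrange that $\delta_o+\delta_1>0$. With the signs of Proposition \ref{prop:second}, put
\begin{gather*}
R_1=(u_1+u_2)(u_3+u_4),\qquad R_2=(u_1+u_3)(u_2+u_4),\\
R_3=(u_1+u_4)(u_2+u_3).
\end{gather*}

\begin{lemma}\label{lem:fourth}
For $\fp\notin S$, the three valuations $v_\fp(R_i)$ are even and congruent modulo $4$.
\end{lemma}
\begin{proof}
If $\fp\nmid w$ they are zero, by \eqref{eq:cover} and Proposition \ref{prop:second}. If $\fp\mid w$, then $u_j\equiv s_ju$ for a unit $u$ and signs $s_j$. If $s_j=s_k$, then $u_j+u_k$ is a unit. Otherwise $\fp\nmid D_{jk}$ and $v_\fp(u_j+u_k)=2v_\fp(w)$. The parity of the number of factors of the second kind in $R_i$ depends only on $s_1s_2s_3s_4$.
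\end{proof}

By Faltings' theorem \cite{faltings} for diagonal plane quartics, a fixed linear relation with three nonzero coefficients has only finitely many solutions in $(\cO_S^\times K^{\times4})^3$, up to scaling.

\begin{proposition}\label{prop:third}
For most $\bt$, the ratio $\rho=R_1/R_2$ lies in a finite set which is independent of $\bt$ and of the point.
\end{proposition}
\begin{proof}
Suppose first that $\delta_1=\dots=\delta_4=0$. The identity
\[
(u_1-u_2)(u_3-u_4)-(u_1-u_3)(u_2-u_4)+(u_1-u_4)(u_2-u_3)=0
\]
and \eqref{eq:cover} give
\[
\frac{\Delta_{12}\Delta_{34}}{R_1}-\frac{\Delta_{13}\Delta_{24}}{R_2}+\frac{\Delta_{14}\Delta_{23}}{R_3}=0.
\]
The numerators are nonzero constants, so Lemma \ref{lem:fourth} and Faltings' theorem apply.

In the remaining case $\sqrt{-1}\in K$, and we take $\ell=4$. Since $R_2-R_1=(u_1-u_4)(u_2-u_3)$, we have
\[
1-\rho=D_{14}D_{23}\,w^4/(R_2R_3).
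\]
Write $D_{14}D_{23}$ as an $S$-unit times $D:=\prod A_e^{n_e}$. Then $n_e\in\{0,1,2\}$ and $\sum n_e\equiv2$ modulo $4$. Moreover $n_e=1$ for $e$ of type $\{o,1\}$, and such an $e$ exists. By Lemma \ref{lem:fourth},
\[
\rho\in\cO_S^\times K^{\times4},\qquad1-\rho\in D\cdot\cO_S^\times K^{\times4}.
\]
It follows that $\rho\equiv1$ modulo every prime outside $S$ dividing $D$. So by Lemma \ref{lem:degree} we may assume that $\rho=(Y_1/Y_2)^4$, with $Y_1,Y_2\in\cO_S$ coprime. The four numbers $Y_1-\zeta Y_2$, for $\zeta\in\mu_4$, are pairwise coprime. Their product lies in $\kappa''DK^{\times4}$, where $\kappa''$ is one of finitely many $S$-units. Fix $\kappa''$.

Take $M=(\Z/4)^{\mu_4}$ and $\xi=(Y_1-\zeta Y_2)_\zeta$. If $n_e=0$, put $C_e=\{0\}$ and $G_{e,0}=M$. If $n_e>0$ and $\fp\in P_e$, then $v_\fp(\xi)=n_e\be_\zeta$ for some $\zeta$, and
\begin{equation}\label{eq:quartic}
Y_1-\zeta'Y_2\equiv(\zeta-\zeta')Y_2\pmod\fp\qquad(\zeta'\neq\zeta).
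\end{equation}
The symbol of the fourth factor is determined by these and by $[\kappa''D,\fp]$. As $-3\equiv1$ modulo $4$, all four symbols equal $[Y_2,\fp]$ plus a quantity depending only on $\fp$, $\zeta$ and $\bt$ modulo $\fp^2$. So $\xi$ solves a system with $C_e=\{n_e\be_\zeta:\zeta\in\mu_4\}$ and $G_{e,c}=\langle\one\rangle$.

Distinct labels in $C_e$ are distinct modulo $\one$, so $\sigma_e(U)\leq1$ for all $e$ and $U$. Let $U$ be relevant, so that its image $\overline U$ in $M/\langle\one\rangle$ is nonzero, and let $n_e=1$. If $\sigma_e(U)=1$, then some coset of $\overline U$ consists of images of labels. It contains two of them, $\be_\zeta$ and $\be_{\zeta'}$, and hence contains $2\be_\zeta-\be_{\zeta'}$. But this vector does not have three equal coordinates. So $\sigma_e(U)<1$, and the system is overdetermined.

By Theorem \ref{thm:sieve}, for most $\bt$ each $P_e$ with $n_e>0$ carries a single label $n_e\be_{\zeta_e}$. Put $g_\zeta=\sum_{\zeta_e=\zeta}n_e$. By \eqref{eq:quartic} and Lemma \ref{lem:degree}, for each such $e$ the three numbers $g_{\zeta'}$ with $\zeta'\neq\zeta_e$ are congruent modulo $4$. If two of the $\zeta_e$ differed, all four $g_\zeta$ would be congruent, contradicting $\sum g_\zeta\equiv2$. Hence three of the numbers $Y_1-\zeta Y_2$ lie in $\cO_S^\times K^{\times4}$. They satisfy a fixed linear relation, so Faltings' theorem leaves finitely many values of $Y_1/Y_2$.
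\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
By Proposition \ref{prop:third}, it suffices to show that each pair $(o,\rho)$ arises only for a set of $\bt$ of density zero. The product of $R_1-\rho R_2$ over all changes of sign of $u_1,\dots,u_4$ is a form in the $u_j^2$. Substituting $B_j/\Delta_{oj}$ for $u_j^2$ and clearing denominators, we obtain a bihomogeneous polynomial $\Psi(\bx,\bt)$ which vanishes at our point.

The polynomial $\Psi$ is not zero. Indeed, the functions $B_j/\Delta_{oj}$ are independent modulo squares in $K(\bx,\bt)$, so the six products of two of their square roots are linearly independent, and $u_1u_3$ occurs in $R_1-\rho R_2$ with coefficient $1$.

An irreducible factor of $\Psi$ whose degree in $\bx$ is not $1$ has a zero in $\mathbb P^1(K)$ only for a thin set of $\bt$. A factor of degree $1$ has the form $\langle\bx,\mathbf b(\bt)\rangle$. If it vanishes at our point and $\mathbf b(\bt)\neq0$, then $F(\mathbf b(\bt),\bt)$ is a nonzero square. But $F(\mathbf b(\bt),\bt)$ is a binary form of odd degree, so this also confines $\bt$ to a thin set. Thin subsets of $\cO^2$ have density zero \cite[\S13.1]{serre}.
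\end{proof}

\section{Local conditions at small primes}\label{sec:small}

We return to the setting of section \ref{sec:conditions} and begin the proof of Theorem \ref{thm:sieve}. Implied constants may depend on $K$, $\Pi$, $M$ and the $L_e$, but not on $\beta$.

\subsection{Sieve bounds}
We use the fundamental lemma of the sieve in the following form \cite[Theorem 19.1]{kouk}. Let $k\geq2$, let $P$ be a product of distinct primes at most $y$, and let $R=y^s$ with $s$ large in terms of $k$. There are weights $\lambda_r^\pm\in\{0,\pm1\}$, supported on the divisors $r\leq R$ of $P$, such that
\[
\sum_{r\mid m}\lambda_r^-\leq1_{(m,P)=1}\leq\sum_{r\mid m}\lambda_r^+,\qquad\sum_r\lambda_r^\pm h(r)=\bigl(1+O_k(s^{-s/2})\bigr)\prod_{p\mid P}(1-h(p))
\]
for every positive integer $m$ and every multiplicative $h$ with $0\leq h(p)\leq\min(k/p,1-1/k)$.

Applied to lattice points in a box, together with Mertens' theorem for $K$, this gives the following standard upper bounds. Here $c_0>0$ is a small constant and $\fm$ is a squarefree ideal prime to $S$.
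\begin{enumerate}
\item[(S1)] (Brun--Titchmarsh.) Let $\Nm\fm\leq Z^{c_0}$. The sum of $1/\Nm\fq$ over the primes $\fq\nmid\Pi\fm$ with $Z^{1/2}<\Nm\fq\leq Z$, and with prescribed symbols $[\pi_\fq,\fp]$ for all $\fp\mid\fm$, is $O(\prod_{\fp\mid\fm}\ell^{-1})$.
\item[(S2)] Let $2\leq y\leq T^{c_0}$ and $\Nm\fm\leq T^{c_0}$. The number of $\bt$ with $\|\bt\|\ll T$ in a given class modulo $\fm^2$, such that no $\fp\nmid\Pi\fm$ of norm at most $y$ divides $\prod A_e$, is
\[
\ll T^{2\nu}(\log y)^{-n}\,\Nm\fm^{-4}\prod_{\fp\mid\fm}(1-n/\Nm\fp)^{-1}.
\]
\item[(S3)] For fixed $\theta>0$ and large $T$, the proportion of $\bt$ with $\|\bt\|\leq T$ for which $A_e$ has no prime factor with norm in $(T^\theta,T^{c_0}]$ is $O(\theta)$.
\end{enumerate}

\subsection{A first moment estimate}
Fix an overdetermined system with $0\in C_e$ for all $e$. Any set of labels then generates a subgroup which is zero or relevant. Choose $0<\epsilon_0\leq1$ with $\sigma(U)\leq n-\epsilon_0$ for all relevant $U$.

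A \emph{configuration} $\omega$ is a finite set of primes outside $S$, each equipped with an index $e_\fp\in E$ and a label $c_\fp\in C_{e_\fp}$. Put
\[
\Nm\omega=\prod_{\fp\in\omega}\Nm\fp,\qquad\mathrm{wt}(\omega)=\prod_{\fp\in\omega}\frac1{\Nm\fp-n}.
\]
A \emph{target} is any function $\beta(\fp,e,c)$ with values in $M$. Each $\bt$ gives a target $\beta_\bt=\beta(\cdot,\cdot,\cdot,\bt)$. For a subgroup $U$, let $p_U(\omega,\beta)$ be the proportion of $(\alpha_\fp)\in U^\omega$ satisfying
\begin{equation}\label{eq:test}
\alpha_\fp+\sum_{\fq\in\omega}[\pi_\fq,\fp]\,c_\fq\in\beta(\fp,e_\fp,c_\fp)+G_{e_\fp,c_\fp}\qquad\text{for all }\fp\in\omega.
\end{equation}
The $\alpha_\fp$ stand for the contribution of larger primes whose labels generate $U$. For $Z\geq16$ define
\[
W_U(Z)=\sup_\beta\sum_\omega\mathrm{wt}(\omega)\,p_U(\omega,\beta),
\]
where $\omega$ runs over the configurations whose primes have norm at most $Z$. Define $W_U'(Z)$ in the same way, keeping only those $\omega$ which contain a prime $\fq$ with $\Nm\fq>Z^{1/2}$ and $c_\fq\notin U$.

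\begin{proposition}\label{prop:moment}
The quantity $W'_0(Z)$, and $W_U(Z)$ for each relevant $U$, are
\[
\ll(\log Z)^{n-\epsilon_0}(\log\log Z)^{O(1)}.
\]
\end{proposition}
\begin{proof}
We first show that, for $U$ zero or relevant,
\begin{equation}\label{eq:rec1}
W'_U(Z)\ll(\log\log Z)^{O(1)}\Bigl(1+\sum_{U'\supsetneq U}W_{U'}(Z)\Bigr),
\end{equation}
the sum being over relevant $U'$. We may assume that $Z$ is large. Put $r=(\log\log Z)^2$ and $Z_0=Z^{1/r}$. Split $\omega$ into the prime $\fq$, the set $\omega_0$ of primes of norm at most $Z_0$, and the rest $\omega_1$. Keep the conditions \eqref{eq:test} only at the primes of $\omega_0$. The possible $\omega_1$ have total weight $r^{O(1)}$, and for fixed $\omega_1$ its symbols can be absorbed into the target.

By Rankin's trick with exponent $1/\log Z_0$, the $\omega_0$ with $\Nm\omega_0>Z^{c_0}$ have total weight $\ll\exp(-c_0r)(\log Z)^{O(1)}\ll1$. For any other $\omega_0$, fix the index and label of $\fq$ and sum over $\fq$ using (S1). Up to a constant factor, this replaces the symbols $[\pi_\fq,\fp]$, for $\fp\in\omega_0$, by independent uniform elements of $\Z/\ell$. The elements $\alpha_\fp+[\pi_\fq,\fp]c_\fq$ then become independent and uniform in $U'=U+\langle c_\fq\rangle$. Summing over $\omega_0$ gives \eqref{eq:rec1}.

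Next we show that, for $U$ relevant,
\begin{equation}\label{eq:rec2}
W_U(X)\ll(\log X)^{\sigma(U)}+\sum_{Z\leq X^2}\Bigl(\frac{\log X}{\log Z}\Bigr)^{\sigma(U)}W'_U(Z),
\end{equation}
where $Z$ runs over the numbers $16^{2^j}$ with $j\geq0$. The conditions \eqref{eq:test} are independent, and the one at $\fp$ has probability at most $[U+G_{e_\fp,c_\fp}:G_{e_\fp,c_\fp}]^{-1}$. So the $\omega$ with all labels in $U$ contribute at most
\[
\prod_{\fp\notin S,\ \Nm\fp\leq X}\Bigl(1+\frac{\sigma(U)}{\Nm\fp-n}\Bigr)\ll(\log X)^{\sigma(U)}.
\]
For any other $\omega$, choose $Z$ so that the largest norm of a prime with label outside $U$ lies in $(Z^{1/2},Z]$. The primes of norm greater than $Z$ have labels in $U$, so their symbols do not affect the probability of any condition. As before they contribute a factor $O((\log X/\log Z)^{\sigma(U)})$, and the remaining primes contribute at most $W'_U(Z)$. This proves \eqref{eq:rec2}.

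The sum in \eqref{eq:rec2} has $O(\log\log X)$ terms. The proposition now follows from \eqref{eq:rec1} and \eqref{eq:rec2} by descending induction on $U$.
\end{proof}

Say that $\omega$ \emph{fits $\bt$ up to $y$} if each $\fp\in\omega$ divides $A_{e_\fp}$, and $\omega$ contains every prime outside $S$ of norm at most $y$ which divides $\prod A_e$.

\begin{lemma}\label{lem:transfer}
Let $2\leq y\leq T^{c_0}$, and let $\Omega$ be a set of configurations with $\Nm\omega\leq T^{c_0}$. Then
\[
\sum_{\|\bt\|\ll T}\ \sum_{\substack{\omega\in\Omega\\ \omega\text{ fits }\bt\text{ up to }y}}p_U(\omega,\beta_\bt)\ll\frac{T^{2\nu}}{(\log y)^n}\sup_\beta\sum_{\omega\in\Omega}\mathrm{wt}(\omega)\,p_U(\omega,\beta).
\]
\end{lemma}
\begin{proof}
For each pair $(\fp,e)$ choose, independently and uniformly, one of the $\Nm\fp^3$ classes $\bt_{\fp,e}$ modulo $\fp^2$ on which $L_e$ vanishes modulo $\fp$. This gives a random target $\beta(\fp,e,c,\bt_{\fp,e})$. By (S2), each $\omega$ contributes $\ll T^{2\nu}(\log y)^{-n}\mathrm{wt}(\omega)$ times the expected value of $p_U(\omega,\cdot)$ at this target. Now sum over $\omega$.
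\end{proof}

\section{Local conditions at large primes}\label{sec:large}

\subsection{Moving a factor between two divisors}
Fix $k\geq1$. By a \emph{correlation of order $k$} we mean a function on $K$ of the form
\[
\Phi(h)=\frac1N\sum_{x\in K}\prod_{j=1}^kF_j(x+b_jh),
\]
where $b_j\in K$, and each $F_j:K\to\C$ is bounded by $1$ and supported on at most $N$ points. Thus $|\Phi|\leq1$. The next lemma is a version of the generalised von Neumann inequality, with the weight placed on the common difference as in \cite{FHK}. For $\iota\in\{0,1\}^k$, write $\alpha_\iota$ for $\alpha$ or $\overline\alpha$ according as $\iota$ has an even or odd number of nonzero entries.

\begin{lemma}\label{lem:vN}
Let $\Phi$ be a correlation of order $k$, and let $\alpha:\cO\to\C$ be supported on $\|d\|\leq X$, with $X\geq1$. Then
\[
\Bigl|\sum_d\alpha(d)\Phi(d)\Bigr|^{2^k}\ll X^{\nu(2^k-k-1)}\sum_{d\in\cO,\ \bh\in\cO^k}\ \prod_{\iota\in\{0,1\}^k}\alpha_\iota(d+\iota\cdot\bh).
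\]
\end{lemma}
\begin{proof}
For $k=1$, the function $\Phi$ is constant and the sum on the right is $|\sum\alpha(d)|^2$. For $k>1$, translate $x$ so that $b_k=0$, and apply Cauchy--Schwarz in $x$. This gives
\[
\Bigl|\sum_d\alpha(d)\Phi(d)\Bigr|^2\leq\sum_{\|h\|\leq2X}\Bigl|\sum_d\alpha(d)\overline{\alpha(d+h)}\,\Phi_h(d)\Bigr|,
\]
where $\Phi_h$ is the correlation of order $k-1$ formed from the functions $F_j(x)\overline{F_j(x+b_jh)}$. Conclude by H\"older's inequality and induction.
\end{proof}

\begin{proposition}\label{prop:switch}
There is a constant $0<c_1<1$, depending only on $K$ and $k$, with the following property. Let $X,X'\geq z\geq1$. Let $B$, $B'$ and $B''$ be convex subsets of $K_\R$, with $\|\cdot\|\leq X$ on $B$ and $\|\cdot\|\leq X'$ on $B'$. Let $q\leq z^{c_1}$ be a positive integer, and let $\psi:(\cO/q)^2\to\C$ be bounded by $1$. Suppose that
\[
\psi(\lambda_0d,d')=\zeta\,\psi(d,\lambda_0d')\qquad\text{for all }d,d',
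\]
where $\lambda_0\in(\cO/q)^\times$ and $\zeta\neq1$ is an $\ell$th root of unity. Then for every correlation $\Phi$ of order $k$,
\[
\mathcal S:=\sum_{\substack{d\in B\cap\cO,\ d'\in B'\cap\cO\\ dd'\in B''}}\psi(d,d')\Phi(dd')\ll(XX')^\nu z^{-c_1}.
\]
\end{proposition}
\begin{proof}
We may assume that $z$ is large. Let $\eta>0$ be small in terms of $K$. Put
\[
H=z^{1/(2^{k+3}\nu)},\qquad\delta=H^{-\eta/(2^{k+3}\nu)},
\]
and define $c_1$ by $\delta=z^{-c_1}$. Given an invertible class modulo $q$, let $\Lambda$ be the set of $\lambda\in\cO$ in that class such that $\|\lambda-H\|\leq\delta H$, the ideal $\lambda\cO$ is squarefree, and $\Nm\lambda$ has no prime factor $p\leq H^\eta$. Without the squarefree condition, the lower bound sieve of level $H^{1/4}$ gives $\gg(\delta H/q)^\nu(\log H)^{-\nu}$ such elements. That condition removes $O(H^{\nu-\eta})$ of them. Hence
\begin{equation}\label{eq:size}
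\#\Lambda\geq H^{\nu-\eta/2^{k+1}}.
\end{equation}
Put
\[
m_\Lambda(d)=\frac1{\#\Lambda}\sum_{\lambda\in\Lambda}\Nm\lambda\cdot1_{\lambda\mid d}.
\]

\emph{Inserting $m_\Lambda$.} Let $\psi_0$ be a $q$-periodic function bounded by $1$, multiplied by the indicator of a convex subset of $\{\|d\|\leq X\}$. We claim that for every correlation $\Phi_0$ of order $k$,
\begin{equation}\label{eq:insert}
\sum_d\psi_0(d)(m_\Lambda(d)-1)\Phi_0(d)\ll\delta X^\nu.
\end{equation}
Apply Lemma \ref{lem:vN} with $\alpha=\psi_0\cdot(m_\Lambda-1)$. The sum on its right side is the average, over all tuples $(\lambda_\iota)\in\Lambda^{2^k}$, of
\begin{equation}\label{eq:cube}
\sum_{d,\bh}\prod_\iota(\psi_0)_\iota(d+\iota\cdot\bh)\bigl(\Nm\lambda_\iota\cdot1_{\lambda_\iota\mid d+\iota\cdot\bh}-1\bigr).
\end{equation}
It suffices to show that this average is $O(X^{\nu(k+1)}H^{-\eta/2})$. Note that $\prod\Nm\lambda_\iota\ll z^{1/8}$.

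Suppose the $\lambda_\iota$ are pairwise coprime. For fixed $\bh$ we are summing, over a convex set, a function of $d$ of size $O(z^{1/8})$ and period $O(qz^{1/8})$. Its mean is zero by the Chinese remainder theorem. So the sum over $d$ is $O(X^{\nu-1}qz^{1/4})$, and \eqref{eq:cube} is $O(X^{\nu(k+1)}z^{-1/2})$.

For any other tuple, let $s_\fl$ be the number of $\lambda_\iota$ divisible by the prime $\fl$. Any two of the linear forms $d+\iota\cdot\bh$ are independent modulo $\fl$. Taking absolute values, we find that \eqref{eq:cube} is
\[
\ll X^{\nu(k+1)}\prod_{s_\fl\geq2}\Nm\fl^{\,s_\fl-2}.
\]
Specify the primes with $s_\fl\geq2$, and which of the $\lambda_\iota$ each divides. There are $\ll H^{2^k\nu}\prod_{s_\fl\geq2}\Nm\fl^{-s_\fl}$ such tuples. Summed over all tuples which are not pairwise coprime, the product in the last display is therefore
\[
\ll H^{2^k\nu}\Bigl(\prod_{\Nm\fl>H^\eta}\bigl(1+2^{2^k}\Nm\fl^{-2}\bigr)-1\Bigr)\ll H^{2^k\nu-\eta}.
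\]
Dividing by $(\#\Lambda)^{2^k}$ and using \eqref{eq:size} proves \eqref{eq:insert}.

\emph{Switching.} Let $\Lambda$ and $\Lambda'$ correspond to the classes $\lambda_0$ and $1$. For fixed $d'$, the function $d\mapsto\Phi(dd')$ is a correlation and the range of $d$ is convex. The same holds with the variables exchanged. Also $\sum_{\|d\|\leq X}m_\Lambda(d)\ll X^\nu$. So by \eqref{eq:insert}, used once in each variable, inserting the factor $m_\Lambda(d)m_{\Lambda'}(d')$ changes $\mathcal S$ by $O(\delta(XX')^\nu)$. The new sum is the average over $(\lambda,\lambda')\in\Lambda\times\Lambda'$ of
\[
\Nm(\lambda\lambda')\sum_{\substack{\lambda h\in B,\ \lambda'h'\in B'\\ \lambda\lambda'hh'\in B''}}\psi(\lambda_0h,h')\,\Phi(\lambda\lambda'hh').
\]
Inserting $m_{\Lambda'}(d)m_\Lambda(d')$ instead gives the same expression with $\psi(h,\lambda_0h')$, and with the ranges $\lambda'h\in B$ and $\lambda h'\in B'$. If exactly one of $\lambda h$ and $\lambda'h$ lies in $B$, then $Hh$ is within $O(\delta X)$ of the boundary of $B$. There are $O(\delta(X/H)^\nu)$ such $h$, and similarly for $h'$. Hence $\mathcal S=\zeta\mathcal S+O(\delta(XX')^\nu)$.
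\end{proof}

\subsection{Proof of Theorem \ref{thm:sieve}}
Almost all $\bt$ have every $P_e$ nonempty. Given a solution $\xi$, let $c_e$ be the label of a prime of largest norm in $P_e$, and write
\[
\xi=\kappa+\sum_eA_e\otimes c_e+\sum_{\fq\in\bigcup P_e}\pi_\fq\otimes c_\fq,\qquad\kappa\in\cO_S^\times\otimes M.
\]
There are finitely many choices of $\kappa$ and $(c_e)$, so fix one. Translate $C_e$ by $-c_e$, and subtract $[\kappa+\sum A_e\otimes c_e,\fp]$ from $\beta$. For regular $\bt$, this symbol depends only on $\bt$ modulo $\fp^2$. The new system is overdetermined and has $0\in C_e$. It has the solution $\sum\pi_\fq\otimes c_\fq$, in which a prime of largest norm in each $P_e$ has label $0$. We must show that the $\bt$ admitting such a solution, with a nonzero label at a prime of norm greater than $Y$, have upper density tending to zero as $Y\to\infty$.

Let $c_1$ be given by Proposition \ref{prop:switch} for $k=n-1$, and put $c_2=\min(c_0,c_1/(8\nu^2))$. Fix a small $\theta>0$, and put $z_j=T^{\theta^{j+1}}$ for $0\leq j\leq\#M$. For large $T$, all but a proportion $O(\theta)$ of the $\bt$ with $\|\bt\|\leq T$ have the following properties.
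\begin{enumerate}[(i)]
\item Each $P_e$ contains a prime of norm greater than $z_0$.
\item The product of the primes of $\bigcup P_e$ of norm at most $z_0^2$ has norm at most $T^{c_0}$.
\item For $j<\#M$, the product of those of norm at most $z_{j+1}$ has norm at most $z_j^{c_2}$.
\end{enumerate}
Here (i) follows from (S3). The other two follow from Markov's inequality, since the sum of $\log\Nm\fp$ over the primes of $\bigcup P_e$ of norm at most $Z$ has mean $O(\log Z)$. We consider only such $\bt$.

\emph{Case 1: every prime of norm greater than $z_0$ has label $0$.} Choose $Z=16^{2^j}$ so that the largest norm of a prime with nonzero label lies in $(Z^{1/2},Z]$. Then $Y<Z\leq z_0^2$. The primes of $\bigcup P_e$ of norm at most $Z$ form a configuration $\omega$ which fits $\bt$ up to $Z$, with $p_0(\omega,\beta_\bt)=1$. By (ii), Lemma \ref{lem:transfer} and Proposition \ref{prop:moment}, the number of these $\bt$ is
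\[
\ll T^{2\nu}\sum_{Z>Y}(\log Z)^{-n}W'_0(Z)\ll T^{2\nu}(\log Y)^{-\epsilon_0/2}.
\]

\emph{Case 2: some prime of norm greater than $z_0$ has a nonzero label.} We show that there are $o(T^{2\nu})$ such $\bt$. As $\theta$ is arbitrary, this will finish the proof.

Let $U_j$ be generated by the labels of the primes of norm greater than $z_j$. These groups are nonzero and increase with $j$, so $U_j=U_{j+1}$ for some $j<\#M$. Write $U=U_j$ and $z=z_j$. Choose primes $\fq_a\in P_{e_a}$ of norm greater than $z$ whose labels $\gamma_a$ are distinct, are nonzero and generate $U$. There are finitely many choices of $j$, $(e_a)$ and $(\gamma_a)$, so fix one.

\emph{A majorant.} Cover the $\pi_\fq$ with $z<\Nm\fq\ll T^\nu$ by $O(\log T)$ disjoint cubes in $K_\R$, on each of which all archimedean absolute values are $\asymp X$ for some $X\geq z^{1/\nu}$. Let $\mathcal D$ be the set of $d\in\cO$ in these cubes with $v_\fp(d)\leq v_\fp(\Pi)$ for all $\fp\in S$. Each ideal of $\cO_S$ has $O(1)$ generators in $\mathcal D$. Put
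\[
u=\frac{\log\log T}{\sqrt{\log\log\log T}},\qquad y=T^{1/u}.
\]
Let $\Theta(d)$ be the indicator that $\Nm d$ has no prime factor $p\leq y$ with $p\nmid\Pi$. Let $\Theta^\pm(d)=\sum_{r\mid\Nm d}\lambda_r^\pm$ be its sieve bounds of level $R=z^{c_2}$.

Fix $C$ so that $\|\bt\|\leq T$ implies $\|A_e\|\leq CT$, and consider all $\bt$ with $0<\|A_e\|\leq CT$ for every $e$. A \emph{factorisation} of such a $\bt$ consists of
\begin{itemize}
\item a configuration $\omega$ with $\Nm\omega\leq z^{c_2}$, whose primes have norm at most $z_{j+1}$,
\item elements $d_a\in\mathcal D$ prime to $\omega$, and elements $d'_e\in\mathcal D$,
\item ideals $\fg_{e,c}$ of $\cO_S$, for $e\in E$ and $c\in U$, with no prime factor of norm at most $z_{j+1}$,
\end{itemize}
such that for every $e$
\[
A_e\cO_S=d'_e\prod_{a:\,e_a=e}d_a\prod_{c\in U}\fg_{e,c}\prod_{\fp\in\omega:\,e_\fp=e}\fp .
\]
We give it the weight $\prod\Theta^+(d_a)\prod\Theta^+(d'_e)\geq0$. Extending $\fq\mapsto\pi_\fq$ multiplicatively, we attach to it the elements
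\[
\alpha_\fp=\sum_a[d_a,\fp]\gamma_a+\sum_{e,c}[\pi_{\fg_{e,c}},\fp]c\in U\qquad(\fp\in\omega).
\]
Let $\mathcal M$ be the total weight, over all $\bt$, of the factorisations which satisfy \eqref{eq:test} for the target $\beta_\bt$. Every $\bt$ that we are counting contributes at least $1$ to $\mathcal M$. Indeed, take $d_a=\pi_{\fq_a}$, let $d'_e$ be the chosen generator of a prime of largest norm in $P_e$ with label $0$, and group the other primes of norm greater than $z_{j+1}$ by their labels.

\emph{Equidistribution of the $\alpha_\fp$.} Fix $\omega$, and fix the class of $\bt$ modulo $Q=(\Nm\omega)^2$. This fixes the target on $\omega$. Expand the indicator of \eqref{eq:test} in characters of $U^\omega$. The coefficients are bounded by $1$, and the trivial character has coefficient $p_U(\omega,\beta_\bt)$. Each character gives a sum
\begin{equation}\label{eq:charsum}
\sum_\bt\prod_e\varphi_e(A_e)
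\end{equation}
over the fixed class, where $\varphi_e$ is supported on the $h\in\cO$ with $0<\|h\|\leq CT$. By the divisor bound, $|\varphi_e|\leq T^{o(1)}$.

A nontrivial character is nontrivial on some $\gamma_a$ in some coordinate $\fp$. For $e=e_a$ and $0<\|h\|\leq CT$ we can then write
\[
\varphi_e(h)=\sum_{\substack{h=bdd'\\ d,d'\in\mathcal D}}\vartheta(b)\chi(d)\Theta^+(d)\Theta^+(d').
\]
Here $d$ and $d'$ stand for $d_a$ and $d'_e$, the element $b$ lies in $\Pi^{-2}\cO$, we have $|\vartheta|\leq T^{o(1)}$, and $\chi$ is a nontrivial character of order dividing $\ell$ modulo $\prod_{\fp\in\omega}\fp$. No character is attached to $d'$.

Use $h=A_e$ and one other form $x=A_{e'}$ as coordinates. The fixed class of $\bt$ becomes a union of $O(1)$ classes $(h_0,x_0)$ modulo $\Pi Q$. Each of the $n-1$ forms other than $A_e$ is a nonzero multiple of $x+b'h$ for some $b'\in K$. So the sum over $x\equiv x_0$ of the product of the other $n-1$ functions is $T^{\nu+o(1)}\Phi(h)$, for a correlation $\Phi$ of order $n-1$.

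Now fix the cubes containing $d$ and $d'$, with scales $X$ and $X'$. Fix also $b$, and the divisors $r\mid\Nm d$ and $r'\mid\Nm d'$ coming from $\Theta^+$. Apart from the convex condition $\|bdd'\|\leq CT$, the remaining coefficient $\psi(d,d')$ has period $q=\Pi^3Qrr'\ll z^{4c_2}$. It is the product of $\chi(d)$, a congruence condition on $dd'$, and conditions on $d$ and on $d'$ which are invariant under $(\cO/q)^\times$. So
\[
\psi(\lambda_0d,d')=\chi(\lambda_0)\psi(d,\lambda_0d')
\]
for every unit $\lambda_0$ modulo $q$, and we may choose one with $\chi(\lambda_0)\neq1$. Proposition \ref{prop:switch}, with $z^{1/\nu}$ in place of $z$, bounds the sum of $\psi(d,d')\Phi(bdd')$ by $O((XX')^\nu z^{-c_1/\nu})$. There are $O((T/(XX'))^\nu)$ values of $b$. Hence \eqref{eq:charsum} is at most $T^{2\nu+o(1)}z^{2c_2-c_1/\nu}$ in absolute value.

There are at most $z^{(4\nu+1)c_2}T^{o(1)}$ choices of $\omega$, of the class and of the character. By the choice of $c_2$, we obtain
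\[
\mathcal M=\mathcal M'+O\bigl(T^{2\nu}z^{-c_1/(10\nu)}\bigr),
\]
where $\mathcal M'$ counts all factorisations, each with its weight multiplied by $p_U(\omega,\beta_\bt)$.

\emph{The main term.} The sieve parameter $s=\log R/\log y$ is $\asymp u$, so $s^{-s/2}\ll_A(\log T)^{-A}$ for every $A$. On a cube of scale $X$, the sum of $\Theta^+-\Theta^-$ is $O(X^\nu s^{-s/2}+X^{\nu-1}R^2)$. As $\Theta^+-\Theta$ takes nonnegative integer values, the sum of $1/\Nm d$ over the $d\in\mathcal D$ with $\Theta^+(d)\neq\Theta(d)$ is $O_A((\log T)^{-A})$. So only $O_A(T^{2\nu}(\log T)^{-A})$ values of $\bt$ have such a $d$ dividing some $\Pi A_e$.

The total weight of the factorisations of $\bt$ is at most a constant times a fixed power of the number of divisors of $\Nm\prod A_e$. By H\"older's inequality its mean square is $(\log T)^{O(1)}$. By Cauchy--Schwarz, we may therefore replace $\Theta^+$ by $\Theta$ in $\mathcal M'$ at a cost of $o(T^{2\nu})$.

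For large $T$ we have $y<z_{j+1}$. So in a factorisation with nonzero $\Theta$-weight, all primes outside $S$ dividing the $d_a$, $d'_e$ and $\fg_{e,c}$ have norm greater than $y$. Hence $\omega$ fits $\bt$ up to $y$. Moreover there are only $O(u)$ such primes, counted with multiplicity, so each pair $(\bt,\omega)$ comes from at most $\exp(O(u))=(\log T)^{o(1)}$ factorisations. Lemma \ref{lem:transfer} and Proposition \ref{prop:moment} now give
\[
\mathcal M\ll T^{2\nu}(\log T)^{o(1)}(\log y)^{-n}W_U(z_{j+1})+o(T^{2\nu})=o(T^{2\nu}).
\]
This completes the proof of Theorem \ref{thm:sieve}. \qed

\section{Examples}

\subsection{One moving branch point}
\begin{proof}[Proof of Theorem \ref{thm:one}]
Let $2g+1$ be whichever of $\deg f$ and $\deg f+1$ is odd, so that $g\geq2$. Take $\bt=(a,b)$ and
\[
F(\bx,\bt)=(ax_1+bx_2)\,x_2^{2g+1}f(x_1/x_2).
\]
One $\delta_j$ is $1$, and the other $2g+1\geq5$ are $0$. Up to a constant, $\Delta$ is the product of the values of $ax_1+bx_2$ at $2g+1$ distinct points of $\mathbb P^1(K)$. So Theorem \ref{thm:main} applies.
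\end{proof}

For instance, $100\%$ of the genus two curves
\[
y^2=(ax+b)\,x(x-1)(x-2)(x-3),\qquad a,b\in\Z,
\]
have exactly six rational points. The curve $y^2-y=x^5-x$, whose seventeen rational points are determined in \cite{dogra}, is isomorphic to the member $(a,b)=(0,1)$ of the family
\[
y^2=(ax+b)(4x^5-4x+1).
\]
Over any number field in which the quintic splits, $100\%$ of the members of this family have exactly six rational points.

\begin{remark}
The exceptional set in Theorem \ref{thm:one} is Zariski dense. Suppose $f\in\cO[x]$, and fix $x_0\in\cO$ with $f(x_0)\neq0$. If $b=f(x_0)v^2-ax_0$ with $v\neq0$, the curve has a non-Weierstrass point above $x_0$. This gives $\gg T^{3\nu/2}$ exceptions of size at most $T$. Our proof gives no rate for the upper bound $o(T^{2\nu})$.
\end{remark}

\begin{remark}
We do not know how to remove two hypotheses of Theorem \ref{thm:main}. The splitting of $\Delta$ into linear forms is what makes Proposition \ref{prop:switch} applicable, so we say nothing over $\Q$ when $f$ is irreducible. The parity of $n$ is what excludes the unwanted monomial solutions, and also any further sections of the family. Because $n$ is odd, scaling $\bt$ twists the curve. In particular Theorem \ref{thm:one} concerns the models $y^2=(ax+b)f(x)$ with $a,b\in\cO$, and does not cover their twists $y^2=(x+b/a)f(x)$.
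\end{remark}

\end{document}
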